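\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CDH}{\mathrm{DH}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}

\title{On (not) predicting the bits of a Diffie--Hellman key}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every bit of the Diffie--Hellman key $g^{xy} \bmod p$ is hard-core for polynomial-size circuits, assuming only that such circuits cannot compute the whole key. More generally, any $O(\log\log p)$ bits, in arbitrary positions, are indistinguishable from the same bits of a random residue. The prime and the generator are fixed, and $g$ may have any order at least $p^{\gamma}$. This settles the bit security problem of Boneh and Venkatesan in the non-uniform model. The proof rests on a translation symmetry that multiplies a large family of keys by one common unknown, together with bounds for the Fourier coefficients of digital conditions. For prime-order subgroups of bounded index, we also lower the number of leading bits needed by a uniform reduction from about $\sqrt{\log p}$ to $O(\log\log p)$.
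\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $p$ be an odd prime with $n$ binary digits, and let $g \in \F_p^\times$ generate a subgroup $G$ of order $N$. The key exchange of Diffie and Hellman \cite{DH76} rests on the expectation that the function
\begin{equation*}
    \CDH_g : G \times G \to G, \qquad \CDH_g(g^x,g^y) = g^{xy},
\end{equation*}
is hard to compute. This is the computational Diffie--Hellman assumption (CDH). On its face, it leaves open the possibility that an eavesdropper learns part of the key, for instance its parity. A bit is called \emph{hard-core} if predicting it noticeably better than a blind guess is as hard as computing the entire secret. Individual bits are known to be hard-core for RSA and for the discrete logarithm \cite{ACGS88,HN04}. The corresponding question for $g^{xy}$ has remained open.

The basic result is due to Boneh and Venkatesan \cite{BV96}, who showed by lattice reduction that computing about $\sqrt{n}$ leading bits of $g^{xy}$ is as hard as computing all of them. This was corrected and extended to subgroups in \cite{GS01}, extended to smaller subgroups in \cite{SW05}, and extended to unreliable oracles, at the price of more bits, in \cite{GNS04}. To our knowledge, every previous polynomial-time reduction for a fixed generator needs at least $n^{1/2-o(1)}$ bits, with or without advice.

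Results on fewer bits have required a change in the problem. One may take the inner product of the key with a fresh random string \cite{GL89}, or make the stronger decisional Diffie--Hellman assumption \cite{FPSZ06}. On elliptic curves and in extension fields, one may ask the predictor to work in many representations of the group \cite{BS01,FGPS13,WZZ14}. Boneh and Venkatesan \cite{BV97} and Akavia \cite{Aka09} solved the underlying hidden number problem from $O(\log n)$ bits and from one bit respectively, given certain discrete logarithms as advice. For the key exchange, however, these are logarithms to the base $g^y$, which changes in every session, so their applications concern related schemes with a fixed base. The existence of a deterministic hard-core predicate is described as a long-standing open problem in \cite{FGPS13,WZZ14}, and the survey of Galbraith, Laity and Shani \cite{GLS16} singles out individual bits in a fixed representation as the main question.

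We answer this question for prime fields, with hardness measured by circuit size. The simplest case comes first.

\subsection{Sample result for a single bit}

Identify $\F_p$ with $\{0,\ldots,p-1\}$ and write $z = \sum_{j<n} z_j 2^j$ with $z_j \in \{0,1\}$. Throughout, $U$ is a uniform element of $\F_p$. Unless we say otherwise, $x$ and $y$ are uniform in $\Z_N = \Z/N\Z$, and $U,x,y$ are independent. The best blind guess for the $j$-th bit of $U$ succeeds with probability
\begin{equation*}
    \beta_j = \max_{b \in \{0,1\}} \PP[U_j = b] \leq \frac12 + \frac{2^{j-1}}{p}.
\end{equation*}

\begin{thm}\label{thm:bit}
Fix $\gamma>0$. Let $(p,g)$ run through a sequence with $p \to \infty$ and $N \geq p^{\gamma}$, and suppose that the smallest circuit computing $\CDH_g$ has size $n^{\omega(1)}$. Then for every $A>0$ and all sufficiently large $p$ in the sequence, every circuit $P$ of size at most $n^A$ satisfies
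\begin{equation*}
    \PP\left[P(g^x,g^y) = (g^{xy})_j\right] \leq \beta_j + n^{-A} \qquad \text{for all } 0 \leq j < n.
\end{equation*}
\end{thm}

In particular, the parity of the key cannot be predicted with probability $\frac12 + n^{-O(1)}$. The hypothesis is worst-case hardness, which follows from the usual non-uniform CDH assumption and is plainly necessary for this conclusion.

\subsection{Summary of results}

For $I \subseteq \{0,\ldots,n-1\}$ put $z_I = (z_j)_{j \in I}$. Our main theorem turns any test that tells $(g^{xy})_I$ from $U_I$ into a circuit for the key. It makes no hardness assumption and places no condition on the factorization of $N$.

\begin{thm}\label{thm:main}
For every $\gamma>0$ there is a $C>0$ with the following property. Let $N \geq p^{\gamma}$, let $I \subseteq \{0,\ldots,n-1\}$, and suppose that $\mathcal{D} : G^2 \times \{0,1\}^I \to \{0,1\}$ satisfies
\begin{equation*}
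    \Bigl| \PP\left[\mathcal{D}(g^x,g^y,(g^{xy})_I) = 1\right] - \PP\left[\mathcal{D}(g^x,g^y,U_I) = 1\right] \Bigr| \geq \varepsilon > 0.
\end{equation*}
Then some circuit with $\mathcal{D}$-gates, of size at most $(2^{|I|} n/\varepsilon)^C$, computes $\CDH_g$ on every input.
\end{thm}

Thus any $O(\log n)$ bits are simultaneously hard-core, whether or not they are consecutive. We deduce this from a statement about additive characters. Write $e(\theta) = \exp(2\pi i \theta)$ and $e_p(z) = e(z/p)$. For $\mathcal{A} : G^2 \to \{0,1\}$ and $\xi \in \F_p$, define the correlation
\begin{equation*}
    c_{\mathcal{A}}(\xi) = \E_{x,y}\left[\mathcal{A}(g^x,g^y)\, e_p(-\xi g^{xy})\right].
\end{equation*}

\begin{thm}\label{thm:character}
For every $\gamma>0$ there is a $C>0$ with the following property. If $N \geq p^{\gamma}$ and $|c_{\mathcal{A}}(\xi)| \geq \delta > 0$ for some $\xi \neq 0$, then some circuit with $\mathcal{A}$-gates, of size at most $(n/\delta)^C$, computes $\CDH_g$ on every input.
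\end{thm}

These circuits contain constants that depend on $p$ and $g$, and we do not know how to find them efficiently. When the oracle makes no errors and reveals a few more bits, we can do without them.

\begin{thm}\label{thm:uniform}
Fix an integer $m \geq 1$ and suppose that $2^m \bmod p$ generates $G$. There is a randomized algorithm which, given $p$, any generator $g$ of $G$, the factorization of $N$, and an oracle for the
\begin{equation*}
    m\left(\lceil \log_2 n \rceil + 3\right) + 3
\end{equation*}
most significant bits of $\CDH_g$, computes $\CDH_g$ on every input in expected time $n^{O(1)}$.
\end{thm}

The hypothesis holds whenever $G$ has prime order and index $m$, provided that $2^m<p$. This includes the squares modulo a large safe prime. It also holds with $m=1$ for $G = \F_p^\times$ when $2$ is a primitive root. In these groups, Theorem~\ref{thm:uniform} improves the $\sqrt{n}$ of \cite{BV96} to $O(\log n)$.

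\subsection{Number-theoretic input}

The proofs start from the identity
\begin{equation}\label{eq:squares}
    \CDH_g(g^{a+r},g^{a-r}) = g^{a^2} \cdot g^{-r^2}.
\end{equation}
Given $g^a$, it lets us question the oracle about the unknown $g^{a^2}$ times a multiplier $g^{-r^2}$ that \emph{does not depend on $a$}. One table of exponents $r$, whose multipliers satisfy useful additive relations in $\F_p$, therefore serves every input. When $N$ is odd, the pair $(a+r,a-r)$ is uniform if $a$ and $r$ are, so the oracle keeps its advantage on average. Finally, computing $g^{a^2}$ is enough to compute $\CDH_g$, as observed by Maurer and Wolf \cite{MW96}. This removes the obstacle to applying the methods of \cite{BV97,Aka09} to the key exchange itself.

Two estimates are needed to carry this out. First, the multipliers lie in $G$, which may be a very sparse subset of $\F_p$. We reach the rest of the field by adding boundedly many of them, using the theorem of Bourgain, Glibichuk and Konyagin.

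\begin{thm}[\cite{BGK06}]\label{thm:BGK}
For every $\gamma>0$ there is a $\nu>0$ such that, for all sufficiently large primes $p$ and all subgroups $G \leq \F_p^\times$ with $|G| \geq p^{\gamma}$,
\begin{equation*}
    \max_{\xi \neq 0} \left| \sum_{z \in G} e_p(\xi z) \right| \leq |G|\, p^{-\nu}.
\end{equation*}
\end{thm}

Second, we must pass from digits to additive characters. The usual $\ell^1$ bound for the Fourier transform of a digital character is $O(n)^{|I|}$ \cite[Lemma 1]{Bou13}, which is polynomial only for bounded $|I|$. In $\ell^s$ with $s>1$, each digit costs only a constant factor. Put $\widehat{\psi}(\xi) = \E[\psi(U) e_p(-\xi U)]$.

\begin{prop}\label{prop:digital}
Let $s>1$, let $\mathbf{b} \in \{0,1\}^I$, and let $\psi$ be the indicator function of $\{z \in \F_p : z_I = \mathbf{b}\}$. Then
\begin{equation*}
    \Bigl(\sum_{\xi \in \F_p} |\widehat{\psi}(\xi)|^s\Bigr)^{1/s} \leq 3n\,(2+\zeta(s))^{|I|+1}.
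\end{equation*}
\end{prop}

\subsection{Discussion}

The assumption in Theorem~\ref{thm:bit} allows the adversary to depend on $p$ and $g$. This is the natural model for a standardized group that is reused in many sessions. If the group is instead sampled afresh, our reduction requires CDH to remain hard given polynomially many bits of advice about the group. We do not obtain a uniform reduction from a single bit. Nor does Theorem~\ref{thm:main} cover subgroups of order $p^{o(1)}$ or elliptic curves. Equation~\eqref{eq:squares} holds on a curve, but our decoding step uses the fact that multiplication by the unknown is an additive map on $\F_p$.

A recent preprint of Zhou \cite{Zho26} states that for every prime $q$ there is an advice string of $O(\log q)$ bits with which discrete logarithms in any group of order $q$ can be computed in polynomial time from a Diffie--Hellman oracle. Granting this, Theorem~\ref{thm:bit} holds for prime $N$ as soon as the discrete logarithm in $G$ requires circuits of size $n^{\omega(1)}$. None of our proofs depends on that result.

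\section{Background}

\subsection{Circuits with oracle gates}

Circuits are Boolean, with gates of fan-in at most two together with gates for a specified oracle. Their size is the number of wires. Any deterministic polynomial-time computation, such as arithmetic in $\F_p$ or $\mathbb{Q}$, can be carried out in polynomial size.

A \emph{random circuit} of size $S$ is a probability distribution on circuits of size at most $S$. The distribution need not be efficiently samplable, but it may not depend on the input. Suppose that a random circuit computes a function on a subset of $G^2$ with probability at least $2/3$ at each input. The majority value of $O(n)$ independent samples is then wrong with probability less than $2^{-2n}$ at each input. Since there are fewer than $2^{2n}$ inputs, some choice of the samples is correct everywhere. We refer to this argument of Adleman \cite{Adl78} as \emph{fixing the randomness}.

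\subsection{Components of the group}\label{ssec:components}

A \emph{component} of $N$ is a prime power $Q = q^f > 1$ that divides $N$ and is coprime to $N/Q$. There are at most $n$ components. Put
\begin{equation*}
    \fa_Q = (N/Q)\Z_N, \qquad H_Q = \{g^a : a \in \fa_Q\}.
\end{equation*}
Reduction modulo $Q$ maps $\fa_Q$ bijectively to $\Z_Q$, and $H_Q = \{z \in \F_p : z^Q = 1\}$. Let $\iota_Q$ be the element of $\fa_Q$ congruent to $1$ modulo $Q$. The $\iota_Q$ are idempotents with sum $1$, so
\begin{equation}\label{eq:components}
    \CDH_g(X,Y) = \prod_Q \CDH_g(X^{\iota_Q},Y^{\iota_Q}).
\end{equation}
It is therefore enough to compute $\CDH_g$ on each $H_Q \times H_Q$. The algorithm of Pohlig and Hellman \cite{PH78} computes discrete logarithms in $H_Q$ in time $q\, n^{O(1)}$, which disposes of small $q$ and in particular of $q=2$. For odd $Q$ we have
\begin{equation}\label{eq:polarization}
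    ab = \left(\frac{a+b}{2}\right)^2 - \left(\frac{a-b}{2}\right)^2 \qquad (a,b \in \fa_Q),
\end{equation}
where halving means multiplication by $(Q+1)/2$.

\subsection{Recovering a residue from leading digits}

Write $\norm{\theta}$ for the distance from $\theta$ to the nearest integer. The following standard lemma assembles a binary expansion from overlapping pieces.

\begin{lem}\label{lem:doubling}
Let $\sigma \in \F_p$ and $\kappa \geq 3$. Let $0 = v_0 < v_1 < \cdots < v_r$ be integers with $v_{i+1}-v_i \leq \kappa-2$ and $v_r \geq n$. From the $v_i$ and from rationals $\vartheta_i$ satisfying
\begin{equation*}
    \norm{\vartheta_i - 2^{v_i}\sigma/p} \leq 2^{-\kappa} \qquad (0 \leq i \leq r),
\end{equation*}
one can compute $\sigma$ in time polynomial in $v_r$ and the length of the input.
\end{lem}

\begin{proof}
Let $\alpha_i = 2^{v_i}\sigma/p \in \mathbb{R}/\Z$. Starting with $y_r = \vartheta_r$, we construct $y_r,\ldots,y_0$ such that
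\begin{equation*}
    \norm{y_i - \alpha_i} \leq 2^{-\kappa-(v_r-v_i)}.
\end{equation*}
Suppose that $y_{i+1}$ is known, and let $d = v_{i+1}-v_i$. The solutions of $2^d y = y_{i+1}$ in $\mathbb{R}/\Z$ are spaced $2^{-d} \geq 4 \cdot 2^{-\kappa}$ apart. One of them lies within $2^{-d}\norm{y_{i+1}-\alpha_{i+1}}$ of $\alpha_i$, and hence within $\frac32 \cdot 2^{-\kappa}$ of $\vartheta_i$. It is therefore the solution nearest to $\vartheta_i$, and we take it as $y_i$. At the end, $\norm{y_0-\sigma/p} \leq 2^{-n-3} < 1/(2p)$, so rounding $py_0$ gives $\sigma$.
\end{proof}

\section{Self-reductions of the Diffie--Hellman function}

The results of this section use only the fact that $G$ is cyclic. We first adapt Equation~\eqref{eq:squares} to composite orders. We then show that it suffices to produce, occasionally, a short list containing $g^{a^2}$.

\subsection{Diagonal translations}

For $Q=1$ or $Q$ an odd component of $N$, define
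\begin{equation*}
    \Omega_Q = \{(x,y) \in \Z_N^2 : x+y \equiv 0 \bmod Q\}.
\end{equation*}
Thus $\Omega_1 = \Z_N^2$.

\begin{lem}\label{lem:translation}
Let $Q$ be an odd component of $N$. The map $(a,(x,y)) \mapsto (x+a,y+a)$ is a bijection from $\fa_Q \times \Omega_Q$ to $\Z_N^2$, and on its domain
\begin{equation*}
    (x+a)(y+a) = a^2 + xy \quad \text{in } \Z_N.
\end{equation*}
\end{lem}

\begin{proof}
Given $(x',y') \in \Z_N^2$, exactly one $a \in \fa_Q$ satisfies $2a \equiv x'+y' \bmod Q$. This proves the first claim. The second holds because $a$ is divisible by $N/Q$ and $x+y$ is divisible by $Q$, so that $a(x+y)=0$.
\end{proof}

The multipliers $g^{xy}$ with $(x,y) \in \Omega_Q$ need not cover $G$. All we require is that they are not too concentrated. For $z \in G$ put
\begin{equation}\label{eq:density}
    w(z) = N \cdot \PP_{(x,y) \in \Omega_Q}[g^{xy} = z].
\end{equation}

\begin{lem}\label{lem:spread}
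If $Q=1$ or $Q$ is an odd component of $N$, then $\E_{z \in G}[w(z)] = 1$ and $\E_{z \in G}[w(z)^2] \leq n^2$.
\end{lem}

\begin{proof}
The first claim is immediate. The second moment equals $N \cdot \PP[xy = x'y']$, where $(x,y)$ and $(x',y')$ are independent and uniform in $\Omega_Q$. Put $M = N/Q$. By the Chinese remainder theorem, this probability is the product of its analogues modulo $Q$ and modulo $M$.

Modulo $Q$ the equation reads $(x-x')(x+x') \equiv 0$. The two factors are independent and uniform because $Q$ is odd. Since $Q$ has at most $n$ divisors, the probability is
\begin{equation*}
    \frac{1}{Q^2}\sum_{u \bmod Q} \gcd(u,Q) = \frac{1}{Q^2}\sum_{d \mid Q} d\,\varphi(Q/d) \leq \frac{n}{Q}.
\end{equation*}
Modulo $M$ all four variables are independent and uniform, and $\E[e(jxy/M)] = \gcd(j,M)/M$. By orthogonality the probability is
\begin{equation*}
    \frac1M \sum_{j \bmod M} \frac{\gcd(j,M)^2}{M^2} = \frac1M \sum_{d \mid M} \frac{\varphi(d)}{d^2} \leq \frac1M \sum_{1 \leq d < 2^n} \frac1d \leq \frac{n}{M}.
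\end{equation*}
Multiplying the two bounds proves the lemma.
\end{proof}

\subsection{From lists of squares to keys}

The next lemma combines the reduction to squaring from \cite{MW96} with the self-corrector of Shoup \cite{Sho97}. We give the proof in the form we need.

\begin{lem}\label{lem:lists}
Let $Q=q^f$ be an odd component of $N$. Suppose that a random circuit of size $S$, on input $g^a$ with $a$ uniform in $\fa_Q$, outputs a list of elements of $\F_p$ which contains $g^{a^2}$ with probability at least $\alpha>0$. Then some circuit of size $(nS/\alpha)^{O(1)}$, with the same oracle, computes $\CDH_g$ on all of $H_Q \times H_Q$.
\end{lem}

\begin{proof}
We discard from every list the entries outside $H_Q$. Fix any $a \in \fa_Q$ and choose $r \in \fa_Q$ uniformly. Running the circuit on $g^{a+r}$ and multiplying each entry by $(g^a)^{-2r}g^{-r^2}$ gives a list containing $g^{a^2}$ with probability at least $\alpha$. The union of $\lceil 5/\alpha \rceil$ independent such lists contains it with probability at least $0.99$.

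Apply this to $(a+b)/2$ and $(a-b)/2$ and form all quotients. By Equation~\eqref{eq:polarization}, we obtain a random circuit $\mathcal{L}$ such that, for every $a,b \in \fa_Q$, the list $\mathcal{L}(g^a,g^b) \subseteq H_Q$ contains $g^{ab}$ with probability at least $0.98$. Its size and its list length are at most some $K = (nS/\alpha)^{O(1)}$.

If $q \leq 100K^2$, we use the Pohlig--Hellman algorithm instead. Otherwise choose $c \in \{0,\ldots,Q-1\}$ and $r \in \fa_Q$ uniformly and independently, and use independent samples of $\mathcal{L}$ to compute
\begin{equation*}
    \mathcal{L}_1 = \mathcal{L}(g^a,g^b), \qquad \mathcal{L}_2 = \mathcal{L}(g^{ca+r},g^b).
\end{equation*}
Output the first $z \in \mathcal{L}_1$ such that $z^c (g^b)^r \in \mathcal{L}_2$. With probability at least $0.96$, the value $g^{ab}$ lies in $\mathcal{L}_1$ and passes this test.

Any other entry has the form $z = g^{ab}h$ with $1 \neq h \in H_Q$, and then
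\begin{equation*}
    z^c (g^b)^r = g^{(ca+r)b}\, h^c.
\end{equation*}
Because $r$ is uniform, $c$ is independent of the triple $(ca+r,\mathcal{L}_1,\mathcal{L}_2)$. Conditionally on this triple, $h^c$ is uniform in a group of order at least $q$, so $z$ passes with probability at most $K/q$. The probability that some wrong entry passes is thus at most $K^2/q < 0.01$. The output is correct with probability at least $0.95$ at every input, and we finish by fixing the randomness.
\end{proof}

\section{Harmonic analysis on multiplicative subgroups}

In Sections~\ref{ssec:lifting} and~\ref{ssec:decoding} we assume that $N \geq p^{\gamma}$ and that $p$ is large enough for Theorem~\ref{thm:BGK}. Implied constants may depend on $\gamma$. Let $Q$ be $1$ or an odd component of $N$. For $\Phi : \Omega_Q \to \{0,1\}$ and $\sigma \in \F_p$, define
\begin{equation*}
    \Phi^{\sharp}(\sigma) = \E_{(x,y) \in \Omega_Q}\left[\Phi(x,y)\, e_p(-\sigma g^{xy})\right].
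\end{equation*}
We will show that $\Phi^\sharp$ is large at few points, and that these points can be found from queries chosen without reference to $\Phi$.

\subsection{Lifting to the field}\label{ssec:lifting}

Sums of subgroup elements were used in hidden number problems by Shparlinski and Winterhof \cite{SW04,SW05}. We use a weighted version of this idea. Put $k = \lceil 1/\nu \rceil$, with $\nu$ as in Theorem~\ref{thm:BGK}, and let
\begin{equation*}
    \rho(u) = \frac{p}{N^k}\, \#\{(z_1,\ldots,z_k) \in G^k : z_1+\cdots+z_k = u\}.
\end{equation*}
By orthogonality,
\begin{equation*}
    |\rho(u)-1| \leq \sum_{\xi \neq 0} \left|\E_{z \in G}[e_p(\xi z)]\right|^k \leq (p-1)p^{-k\nu} < 1.
\end{equation*}
Hence $0<\rho(u)<2$ for every $u \in \F_p$.

\begin{defn}
A \emph{representation} of $u \in \F_p$ is a random tuple $R = (\lambda;\omega_1,\ldots,\omega_k)$ drawn as follows. Choose $(z_1,\ldots,z_k)$ uniformly among the tuples in $G^k$ with sum $u$. Independently for each $i$, choose $\omega_i$ uniformly from $\{(x,y) \in \Omega_Q : g^{xy} = z_i\}$, taking $\omega_i = (0,0)$ if this set is empty. With $w$ as in Equation~\eqref{eq:density}, set
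\begin{equation*}
    \lambda = \rho(u)\prod_{i=1}^k w(z_i), \qquad \Phi[R] = \lambda \prod_{i=1}^k \Phi(\omega_i).
\end{equation*}
\end{defn}

The weight $\lambda$ is a nonnegative rational with denominator $N^k|\Omega_Q|^k$ and with $O(n)$ digits. It vanishes if one of the sets above is empty. Given $R$, we can compute $\Phi[R]$ with $k$ queries to $\Phi$.

\begin{lem}\label{lem:lifting}
Let $u$ be uniform in $\F_p$ and let $R$ be a representation of $u$. For every $\Phi : \Omega_Q \to \{0,1\}$ and every $\sigma \in \F_p$,
\begin{equation}\label{eq:moments}
    \E\left[\Phi[R]\, e_p(-\sigma u)\right] = \Phi^{\sharp}(\sigma)^k, \qquad \E\left[\Phi[R]\right] \leq 1, \qquad \E\left[\Phi[R]^2\right] \leq 2n^{2k}.
\end{equation}
Consequently,
\begin{equation}\label{eq:restriction}
    \sum_{\sigma \in \F_p} |\Phi^{\sharp}(\sigma)|^{2k} \leq 2n^{2k}.
\end{equation}
\end{lem}

\begin{proof}
A given tuple $(z_1,\ldots,z_k)$ is drawn with probability $N^{-k}/\rho(z_1+\cdots+z_k)$. Let $\phi(z)$ be the mean of $\Phi$ on $\{(x,y) \in \Omega_Q : g^{xy}=z\}$, or $0$ if this set is empty. The first expectation is then
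\begin{equation*}
    N^{-k} \sum_{z_1,\ldots,z_k \in G}\ \prod_{i=1}^k w(z_i)\phi(z_i)e_p(-\sigma z_i) = \Phi^{\sharp}(\sigma)^k.
\end{equation*}
Taking $\sigma = 0$ gives the second claim. For the third, Lemma~\ref{lem:spread} yields
\begin{equation*}
    \E\left[\Phi[R]^2\right] \leq \E[\lambda^2] = N^{-k}\sum_{z_1,\ldots,z_k \in G} \rho(z_1+\cdots+z_k)\prod_{i=1}^k w(z_i)^2 \leq 2n^{2k}.
\end{equation*}
Finally, the function $u \mapsto \E[\Phi[R] \mid u]$ has Fourier coefficients $\Phi^\sharp(\sigma)^k$ and mean square at most $2n^{2k}$. Equation~\eqref{eq:restriction} follows from Parseval's identity.
\end{proof}

\subsection{Finding a large coefficient}\label{ssec:decoding}

Large Fourier coefficients on $\F_p$ can be located by the algorithms of Akavia, Goldwasser and Safra \cite{AGS03} and Akavia \cite{Aka09}. Since our function values are random and are controlled only in mean square, we give a direct argument. Its main device, sampling along a random progression and guessing the phase of the common difference, goes back to \cite{ACGS88}.

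\begin{prop}\label{prop:decoding}
Let $0<\delta \leq 1$. There is a random circuit with $\Phi$-gates, of size $(n/\delta)^{O(1)}$, whose distribution depends only on $p,g,Q,k,\delta$ and which has the following property. For every $\Phi : \Omega_Q \to \{0,1\}$ and every $\sigma$ with $|\Phi^\sharp(\sigma)| \geq \delta$, it outputs a list containing $\sigma$ with probability at least $1/2$.
\end{prop}

\begin{proof}
Decreasing $\delta$ by a factor of at most two, we may assume that $1/\delta$ is an integer. Put
\begin{equation*}
    \eta = \delta^k, \qquad V = 2n^{2k}, \qquad L = 1600(n+2)V\eta^{-2}, \qquad T = 300(n+2)L\eta^{-1}.
\end{equation*}
If $L>p$, the circuit can list all of $\F_p$, so assume that $L \leq p$.

Let $h$ range over the $n+2$ integers $0,1,2,4,\ldots,2^n$. Choose $u,d \in \F_p$ uniformly and independently. For each $h$ and each $0 \leq l < L$, use fresh randomness to draw a representation $R_{h,l}$ of
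\begin{equation*}
    u_{h,l} = u+h+ld.
\end{equation*}
These representations are built into the circuit. The circuit computes the numbers $Y_{h,l} = \Phi[R_{h,l}]$, which define the trigonometric polynomials
\begin{equation*}
    Z_h(\theta) = \frac1L \sum_{l<L} Y_{h,l}\, e(-l\theta).
\end{equation*}
For each $\theta \in \{0,1/T,\ldots,(T-1)/T\}$ it produces one entry of the list, as follows.
\begin{enumerate}
    \item Compute a rational complex number $\widetilde{Z}_h$ within $\eta/20$ of $Z_h(\theta)$, for every $h$.
    \item For $0 \leq j \leq n$, compute a rational $\vartheta_j$ within $1/16$ of $(\arg \widetilde{Z}_{2^j} - \arg \widetilde{Z}_0)/(2\pi)$ modulo $1$, with the convention $\arg 0 = 0$.
    \item Run the algorithm of Lemma~\ref{lem:doubling} on the $\vartheta_j$, with $\kappa=3$ and $v_j=j$.
\end{enumerate}
This takes size $(n/\delta)^{O(1)}$.

Now fix $\Phi$ and $\sigma$ as in the statement, and put $\mu = \Phi^\sharp(\sigma)^k$, so that $|\mu| \geq \eta$. For fixed $h$, the points $u_{h,l}$ are uniform and pairwise independent, because $L \leq p$. The variables $Y_{h,l}\,e_p(-\sigma u_{h,l})$ are therefore pairwise independent. By Equation~\eqref{eq:moments}, they have mean $\mu$ and variance at most $V$. Chebyshev's inequality and a union bound show that
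\begin{equation}\label{eq:chebyshev}
    \left|\frac1L\sum_{l<L} Y_{h,l}\,e_p(-\sigma u_{h,l}) - \mu\right| \leq \frac{\eta}{20} \quad \text{for all } h,
\end{equation}
except with probability at most $400(n+2)V/(L\eta^2) = 1/4$. Similarly, since $Y_{h,l} \geq 0$ and $\E[Y_{h,l}] \leq 1$, Markov's inequality shows that
\begin{equation}\label{eq:markov}
    \frac1L \sum_{l<L} Y_{h,l} \leq 4(n+2) \quad \text{for all } h,
\end{equation}
except with probability at most $1/4$. We claim that $\sigma$ is listed whenever both inequalities hold.

Let $\theta_0 = \sigma d/p$. Equation~\eqref{eq:chebyshev} says that $Z_h(\theta_0)$ is within $\eta/20$ of $\mu\, e_p(\sigma(u+h))$. Equation~\eqref{eq:markov} gives $|Z_h'| \leq 8\pi(n+2)L$ everywhere. At the grid point $\theta$ nearest to $\theta_0$ modulo $1$, we thus have
\begin{equation*}
    |Z_h(\theta)-Z_h(\theta_0)| \leq \frac{4\pi(n+2)L}{T} < \frac{\eta}{20}.
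\end{equation*}
For this $\theta$ it follows that
\begin{equation*}
    \widetilde{Z}_h = \mu\, e_p(\sigma(u+h))\,(1+E_h), \qquad |E_h| \leq \frac{3}{20}.
\end{equation*}
The unknown factor $\mu\, e_p(\sigma u)$ cancels in step (2), leaving
\begin{equation*}
    \norm{\vartheta_j - \frac{2^j\sigma}{p}} \leq \frac{1}{16} + \frac{2\arcsin(3/20)}{2\pi} < \frac18.
\end{equation*}
By Lemma~\ref{lem:doubling}, step (3) returns $\sigma$.
\end{proof}

\subsection{Fourier coefficients of digital conditions}

We prove Proposition~\ref{prop:digital} by working modulo $2^n$ and then changing the modulus. Product formulas for digital Fourier transforms, summed one block of digits at a time, are familiar from the work of Mauduit and Rivat \cite{MR10} and Bourgain \cite{Bou13}; we use the product and telescoping formulas in the form given by Pozdnyakov \cite[Section 5.2]{Poz26}. The change of modulus follows an idea described in \cite{GLS16}. For a single bit, Fourier concentration modulo $p$ was proved by Morillo and R\`afols \cite{MR09}.

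For an integer $M \geq 1$, let
\begin{equation}\label{eq:dirichlet}
    F_M(\theta) = \left|\frac1M\sum_{0 \leq z<M} e(z\theta)\right| \leq \min\left(1,\frac{1}{2M\norm{\theta}}\right).
\end{equation}
Expanding $z$ in binary gives
\begin{equation}\label{eq:telescoping}
    F_{2^r}(\theta) = \prod_{0 \leq j<r} |\cos(\pi 2^j\theta)|.
\end{equation}
On each side of the origin in $\mathbb{R}/\Z$, the points $\theta+i/M$ lie at distances at least $0,1/M,2/M,\ldots$ from it. Hence, for all $\theta$ and all $s>1$,
\begin{equation}\label{eq:block}
    \sum_{0 \leq i<M} F_M(\theta+i/M)^s \leq 2+2\sum_{i \geq 1}(2i)^{-s} \leq B, \qquad \text{where } B = 2+\zeta(s).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:digital}]
Extend $\psi$ to $0 \leq z<2^n$ by the same condition $z_I = \mathbf{b}$, and put
\begin{equation*}
    \widetilde{\psi}(l) = 2^{-n}\sum_{0 \leq z<2^n}\psi(z)\,e(-lz/2^n).
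\end{equation*}
Summing over the digits of $z$ separately, we find
\begin{equation*}
    |\widetilde{\psi}(l)| = \prod_{0 \leq j<n}\phi_j(l), \qquad
    \phi_j(l) = \begin{cases} 1/2 & \text{if } j \in I, \\ |\cos(\pi l 2^{j-n})| & \text{if } j \notin I. \end{cases}
\end{equation*}
The factor $\phi_j(l)$ depends only on $l$ modulo $2^{n-j}$, so we may define
\begin{equation*}
    W(u) = \sum_{l \bmod 2^{n-u}}\ \prod_{u \leq j<n}\phi_j(l)^s \qquad (0 \leq u \leq n).
\end{equation*}
We have $W(n)=1$, and $W(u) = 2^{1-s}W(u+1) \leq W(u+1)$ when $u \in I$.

Suppose next that the interval $[u,v)$ is disjoint from $I$. Put $M = 2^{v-u}$ and write $l = l'+i2^{n-v}$ with $0 \leq l'<2^{n-v}$ and $0 \leq i<M$. The factors with $j \geq v$ depend only on $l'$. By Equation~\eqref{eq:telescoping}, the factors with $u \leq j<v$ have product $F_M(l'2^{u-n}+i/M)$. Summing over $i$ with Equation~\eqref{eq:block} gives $W(u) \leq B\,W(v)$. Since the complement of $I$ is a union of at most $|I|+1$ intervals,
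\begin{equation}\label{eq:dyadic}
    \sum_{l \bmod 2^n}|\widetilde{\psi}(l)|^s = W(0) \leq B^{|I|+1}.
\end{equation}

We now change the modulus. Inserting $\psi(z) = \sum_l \widetilde{\psi}(l)e(lz/2^n)$ into the definition of $\widehat{\psi}$ gives
\begin{equation*}
    |\widehat{\psi}(\xi)| \leq \sum_{l \bmod 2^n} K(\xi,l)\,|\widetilde{\psi}(l)|, \qquad K(\xi,l) = F_p\left(\frac{l}{2^n}-\frac{\xi}{p}\right).
\end{equation*}
If either $l$ or $\xi$ is fixed and the other varies, the arguments of $F_p$ are spaced more than $1/(2p)$ apart. By Equation~\eqref{eq:dirichlet}, every row sum and every column sum of $K$ is then at most
\begin{equation*}
    2+2\sum_{1 \leq i<2^n}\frac1i \leq 2n+2 \leq 3n.
\end{equation*}
H\"older's inequality gives $|\widehat{\psi}(\xi)|^s \leq (3n)^{s-1}\sum_l K(\xi,l)|\widetilde{\psi}(l)|^s$. Summing over $\xi$ and applying Equation~\eqref{eq:dyadic}, we obtain $\sum_\xi|\widehat{\psi}(\xi)|^s \leq (3n)^sB^{|I|+1}$, which implies the claim.
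\end{proof}

\section{Proof of the main results}

If $p$ is bounded in terms of $\gamma$, then Theorems~\ref{thm:main} and~\ref{thm:character} follow by tabulating $\CDH_g$ and enlarging $C$. In proving them, we may therefore assume that Theorem~\ref{thm:BGK} applies.

\subsection{Additive characters}

\begin{proof}[Proof of Theorem~\ref{thm:character}]
By Section~\ref{ssec:components}, it suffices to compute $\CDH_g$ on $H_Q \times H_Q$ for each odd component $Q$ of $N$. For $a \in \fa_Q$ define
\begin{equation*}
    \Phi_a : \Omega_Q \to \{0,1\}, \qquad \Phi_a(x,y) = \mathcal{A}(g^xg^a,\,g^yg^a).
\end{equation*}
A circuit with input $g^a$ can simulate a $\Phi_a$-gate using one $\mathcal{A}$-gate and $n^{O(1)}$ further wires. By Lemma~\ref{lem:translation},
\begin{equation*}
    c_{\mathcal{A}}(\xi) = \E_{a \in \fa_Q}\,\E_{(x,y) \in \Omega_Q}\left[\Phi_a(x,y)\,e_p\bigl(-\xi g^{a^2}g^{xy}\bigr)\right] = \E_{a \in \fa_Q}\left[\Phi_a^\sharp\bigl(\xi g^{a^2}\bigr)\right].
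\end{equation*}
Since $|\Phi_a^\sharp| \leq 1$ and $|c_{\mathcal{A}}(\xi)| \geq \delta$, a proportion at least $\delta/2$ of the $a \in \fa_Q$ satisfy
\begin{equation*}
    \bigl|\Phi_a^\sharp\bigl(\xi g^{a^2}\bigr)\bigr| \geq \delta/2.
\end{equation*}

Run the random circuit of Proposition~\ref{prop:decoding} on $\Phi_a$, with parameter $\delta/2$, and divide each entry of its list by $\xi$. The distribution in that proposition does not depend on $a$, so this is a single random circuit with input $g^a$. It has size $(n/\delta)^{O(1)}$, and for uniform $a$ its list contains $g^{a^2}$ with probability at least $\delta/4$. Lemma~\ref{lem:lists} completes the proof.
\end{proof}

\subsection{Arbitrary sets of bits}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $\mathbf{b} \in \{0,1\}^I$, put $\mathcal{A}_{\mathbf{b}}(X,Y) = \mathcal{D}(X,Y,\mathbf{b})$ and let $\psi_{\mathbf{b}}$ be the indicator function of the condition $z_I = \mathbf{b}$. Since $\PP[U_I = \mathbf{b}] = \widehat{\psi}_{\mathbf{b}}(0)$, the hypothesis reads
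\begin{equation*}
    \left|\sum_{\mathbf{b}} \E_{x,y}\left[\mathcal{A}_{\mathbf{b}}(g^x,g^y)\left(\psi_{\mathbf{b}}(g^{xy})-\widehat{\psi}_{\mathbf{b}}(0)\right)\right]\right| \geq \varepsilon.
\end{equation*}
Choose a $\mathbf{b}$ whose term has absolute value at least $2^{-|I|}\varepsilon$, and drop it from the notation. Fourier inversion gives
\begin{equation}\label{eq:inversion}
    2^{-|I|}\varepsilon \leq \sum_{\xi \neq 0}|\widehat{\psi}(-\xi)|\,|c_{\mathcal{A}}(\xi)|.
\end{equation}

Let $\delta = \max_{\xi \neq 0}|c_{\mathcal{A}}(\xi)|$. With $Q=1$ and $\Phi(x,y) = \mathcal{A}(g^x,g^y)$ we have $c_{\mathcal{A}} = \Phi^\sharp$, so Equation~\eqref{eq:restriction} implies
\begin{equation*}
    \sum_{\xi \neq 0}|c_{\mathcal{A}}(\xi)|^{4k} \leq 2n^{2k}\delta^{2k}.
\end{equation*}
Apply H\"older's inequality to Equation~\eqref{eq:inversion} with exponents $s = 4k/(4k-1)$ and $4k$. Since $\zeta(s) \leq s/(s-1) = 4k$, Proposition~\ref{prop:digital} gives
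\begin{equation*}
    2^{-|I|}\varepsilon \leq 3n(4k+2)^{|I|+1}\left(2n^{2k}\delta^{2k}\right)^{1/(4k)} \leq 4n^{3/2}(4k+2)^{|I|+1}\delta^{1/2}.
\end{equation*}
Therefore
\begin{equation*}
    \delta \geq \frac{\varepsilon^2}{16\,n^3\,(8k+4)^{2|I|+2}}.
\end{equation*}
As $k$ depends only on $\gamma$, Theorem~\ref{thm:character} provides a circuit of size $(2^{|I|}n/\varepsilon)^{O(1)}$ for $\CDH_g$. Each of its $\mathcal{A}$-gates is a $\mathcal{D}$-gate with the last argument fixed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bit}]
Suppose that a circuit $P$ of size at most $n^A$ predicts the $j$-th bit with probability greater than $\beta_j+n^{-A}$. Take $I = \{j\}$, and let $\mathcal{D}(X,Y,b) = 1$ exactly when $P(X,Y) = b$. Since $U$ is independent of $(x,y)$, this test accepts $(g^x,g^y,U_j)$ with probability at most $\beta_j$. Theorem~\ref{thm:main} applies with $\varepsilon = n^{-A}$. Replacing each $\mathcal{D}$-gate by a copy of $P$ and a comparison, we obtain an ordinary circuit of size $n^{O_{A,\gamma}(1)}$ for $\CDH_g$. This contradicts the hypothesis once $p$ is large.
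\end{proof}

\subsection{The uniform reduction}

Without advice, we use multipliers that are powers of $t = 2^m$, so that Lemma~\ref{lem:doubling} applies directly. Write $t = g^{\ell}$. The exponent $\ell$ is a unit modulo $N$, but it is not known to the algorithm. Put
\begin{equation*}
    J = \lceil\log_2 n\rceil+3, \qquad \kappa = mJ+2.
\end{equation*}
Diagonal translation reaches only about half of the powers of $t$, so we first need an interval in which the missing ones leave no long gap.

\begin{lem}\label{lem:gaps}
Let $q$ be a prime with $(16nJ)^2 \leq q<2^n$, and call an integer $v$ \emph{good} if $-v$ is a nonzero square modulo $q$. For at least half of the integers $0 \leq v_*<q$, every block of $J$ consecutive integers in $[v_*,v_*+n+2J)$ contains a good one.
\end{lem}

\begin{proof}
Let $\chi$ be the Legendre symbol modulo $q$. Weil's bound states that $|\sum_{v \bmod q}\chi(P(v))| \leq (d-1)\sqrt{q}$ for every squarefree $P \in \F_q[v]$ of degree $d \geq 1$; see \cite[Chapter 11]{IK04}. For uniform $v$ modulo $q$, the probability that none of $v,\ldots,v+J-1$ is good is therefore at most
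\begin{equation*}
    \frac{J}{q}+\E_v\left[\prod_{0 \leq i<J}\frac{1-\chi(-v-i)}{2}\right] \leq \frac{J}{q}+2^{-J}+\frac{J}{\sqrt{q}} \leq \frac{1}{8n}+\frac{2J}{\sqrt q} \leq \frac{1}{4n}.
\end{equation*}
The hypothesis forces $n \geq 14$, so the interval contains $n+J+1 \leq 2n$ blocks. A union bound finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
The oracle returns the top $\kappa+1$ binary digits of the key. Since $p>2^{n-1}$, these determine $\CDH_g(X,Y)/p$ to within $2^{-\kappa}$. By Section~\ref{ssec:components}, it suffices to treat a component $Q=q^f$ with $q \geq (16nJ)^2$. We proceed in three steps.

First, we compute $t^a$ from $g^a$. This is the observation behind the modified key exchange in \cite{BV96}. For $0 \leq j \leq n$ we have
\begin{equation*}
    \CDH_g(g^{a+j},t) = 2^{mj}\,t^a,
\end{equation*}
so Lemma~\ref{lem:doubling} recovers $t^a$ from the answers of the oracle.

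Second, we compute $t^{a^2}$ from $g^a$, for $a \in \fa_Q$. By sampling and testing, we find a $v_*$ as in Lemma~\ref{lem:gaps} after at most two trials on average. The good integers $v_0<\cdots<v_r$ in its interval satisfy $v_{i+1}-v_i \leq J$ and $v_r-v_0 \geq n$. For each $i$, we find a square root $s_i$ of $-v_i$ modulo $Q$, by the usual randomized algorithm modulo $q$ followed by Hensel lifting. Define $x_i,y_i \in \Z_N$ by
\begin{equation*}
    (x_i,y_i) \equiv (s_i,-s_i) \bmod Q, \qquad (x_i,y_i) \equiv (1,v_i) \bmod N/Q.
\end{equation*}
Then $(x_i,y_i) \in \Omega_Q$ and $x_iy_i = v_i$ in $\Z_N$. The first step lets us form $t^{a+x_i}$, and Lemma~\ref{lem:translation} gives
\begin{equation*}
    \CDH_g(t^{a+x_i},g^{a+y_i}) = t^{a^2+v_i} = 2^{m(v_i-v_0)}\,t^{a^2+v_0}.
\end{equation*}
Consecutive exponents of $2$ differ by at most $mJ = \kappa-2$. Lemma~\ref{lem:doubling} therefore recovers $t^{a^2+v_0}$, and hence $t^{a^2}$.

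Third, we remove the unknown $\ell$, as in the work of Cheon and Lee \cite{CL09} on self-bilinear maps. Put $h = g^{\iota_Q}$, so that $h$ generates $H_Q$ and $\CDH_g(h^x,h^y) = h^{xy}$. By the second step and Equation~\eqref{eq:polarization}, we can compute the map
\begin{equation*}
    \Lambda : H_Q \times H_Q \to H_Q, \qquad \Lambda(h^x,h^y) = h^{\ell xy}.
\end{equation*}
The elements $h_i = h^{\ell^{i-1}}$ satisfy $h_1=h$ and $\Lambda(h_i,h_j) = h_{i+j}$. By doubling and adding, $O(n)$ evaluations of $\Lambda$ produce $h_{\varphi(Q)-1} = h^{\ell^{-2}}$, where the inverse is taken modulo $Q$. Finally,
\begin{equation*}
    \Lambda\bigl(\Lambda(h^x,h^y),\,h^{\ell^{-2}}\bigr) = h^{xy}.
\end{equation*}
Every step runs in expected time $n^{O(1)}$, and Equation~\eqref{eq:components} assembles the key.
\end{proof}

\end{document}
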